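# An entire pseudoexponential-like function on the algebraic numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zilber's conjecture on complex exponentiation has a transcendence part, Schanuel's Conjecture, and a geometric part, which implies quasiminimality. Mantova separated the two by constructing a discontinuous, existentially closed exponential on the algebraic numbers.

We show that they can be separated by entire functions. There are periodic, zero-free entire functions, arbitrarily close to $e^{2\pi iz}$ outside a thin set, that make the complex field existentially closed and quasiminimal, and for which the algebraic numbers form an elementary substructure. By contrast, a generic perturbation of the same kind satisfies the analogues of all of Zilber's conjectural axioms.

## 1. Introduction

Zilber [18] conjectured that $\mathbb C_{\exp}$ is *quasiminimal*: every definable subset of $\mathbb C$ is countable or co-countable. He also proposed two axioms that would account for this, Schanuel's Conjecture and a form of existential closure. Bays and Kirby [2] proved that existential closure alone implies quasiminimality.

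One may ask whether the geometric properties have any transcendence content. Mantova [13] constructed an existentially closed exponential with cyclic kernel on $\overline{\mathbb Q}$, so abstractly they need not have any. His function is not analytic, and by the Gelfond–Schneider theorem no non-trivial entire homomorphism preserves $\overline{\mathbb Q}$. We show that once the functional equation is given up, one can have analyticity and quasiminimality as well.

Write $\mathbb C_E=(\mathbb C,+,\cdot,E)$ and
$$T_r=\{q\in\mathbb C:\operatorname{Re}q>r,\ |\operatorname{Im}q|<1\}.$$
Free and rotund varieties are defined in Section 2.1.

**Theorem 1.1.** *For all $\varepsilon,R>0$ there is an entire function $E:\mathbb C\to\mathbb C^*$ such that*

1. *$|E(z)e^{-2\pi iz}-1|<\varepsilon$ whenever $e^{2\pi iz}\notin T_R$;*
2. *$E$ is surjective and its group of periods is $\mathbb Z$;*
3. *the points $(\bar z,E(\bar z))$ are Zariski-dense in every free rotund variety $V\subset\mathbb C^n\times(\mathbb C^*)^n$ of dimension $n$;*
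4. *$\mathbb C_E$ is quasiminimal;*
5. *$\overline{\mathbb Q}$ is closed under $E$, and $\overline{\mathbb Q}_E$ is an elementary substructure of $\mathbb C_E$ over which all transcendental numbers have the same type.*

The set excluded in (1) has area less than $1/R$ in each period strip. By (2), $\mathbb C_E$ defines the integers, as $\mathbb C_{\exp}$ does. By (5), every countable subset of $\mathbb C$ definable with algebraic parameters consists of algebraic numbers.

The function belongs to a Fréchet space of perturbations $E_g$ of $e^{2\pi iz}$, described in Section 2.2. A typical member of that space has the opposite arithmetic behaviour.

**Theorem 1.2.** *For a comeagre set of $g$, the function $E_g$ satisfies (2)–(4) and the analogues (SP), (SEC), (CCP) of Zilber's axioms. These structures $\mathbb C_{E_g}$ have the same first-order theory, and each sentence of that theory holds in $\overline{\mathbb Q}_E$ for some $E$ as in Theorem 1.1.*

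Neither theorem covers $g=0$, and we do not settle Zilber's conjectures for $\exp$ itself.

The closest earlier results concern Liouville functions. Wilkie [16] and Koiran [10] proved that they satisfy Zilber's theory of a generic function [17], and Dmitrieva [5] obtained quasiminimality for generic functions of this kind. That theory is stable, so it does not define $\mathbb Z$. Quasiminimality is also known for blurred exponentiation [9] and for complex powers [6], which are multivalued, and it fails for some entire functions [4]. We know of no earlier entire function shown to be quasiminimal and to define the integers.

On the arithmetic side, Marques and Moreira [14] answered a question of Mahler by constructing transcendental entire functions for which images and preimages of algebraic numbers are algebraic. Periodic points are treated in [3, 11]. Property (5) extends this behaviour to all first-order conditions.

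Section 2 contains the axioms and the construction, and derives the theorems from the results of the remaining sections. The main step is existential closure, proved in Section 4. There we first solve the equations on the union of a graph with some vertical lines, and then imitate those lines by an entire function.

## 2. The construction

### 2.1. Axioms for a periodic function

Two numbers are *congruent* if their difference is an integer. A tuple is *separated* if its coordinates are pairwise incongruent.

Let $V\subset\mathbb C^n\times(\mathbb C^*)^n$ be an irreducible variety with coordinates $(\bar z,\bar w)$. For $J\subset\{1,\dots,n\}$, let $V_J$ be its projection to the coordinates $(z_j,w_j)_{j\in J}$.

**Definition 2.1.** The variety $V$ is *free* if no $z_i$ is constant on $V$ and no $z_i-z_j$ with $i\ne j$ is a constant integer on $V$. It is *rotund* if $\dim V_J\ge|J|$ for all $J$.

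These are the usual notions, adapted to a function whose only functional equation is $E(z+1)=E(z)$. We consider the following properties of such a function. In the last three, $V$ is any free rotund variety of dimension $n$.

- **(SP)** If $\bar z\in\mathbb C^n$ is separated, then $\operatorname{td}(\bar z,E(\bar z))\ge n$.
- **(AS)** If $z_1(t),\dots,z_n(t)$, with $n\ge1$, are non-constant holomorphic germs and $\bar z(0)$ is separated, then $\operatorname{td}(\bar z,E(\bar z)/\mathbb C)\ge n+1$.
- **(EC)** For every Zariski-closed $W\subsetneq V$ and every finite $C\subset\mathbb C$, there is a separated $\bar z$, with no coordinate congruent to an element of $C$, such that $(\bar z,E(\bar z))\in V\setminus W$.
- **(SEC)** If $V$ is defined over a finitely generated field $K$, then some point $(\bar z,E(\bar z))$ is generic in $V$ over $K$.
- **(CCP)** There are at most countably many such generic points.

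Applying (AS) to $(t,t+b)$ shows that every period $b$ is an integer. Applying (EC) to the line $w=c$ shows that $E$ takes every value $c\in\mathbb C^*$.

A *system over* a subfield $k\subset\mathbb C$ consists of $n$ equations in $z_1,\dots,z_n$, each polynomial over $k$ in the $z_j$ and finitely many $E^{(l)}(z_j)$. A solution is *regular* if the Jacobian determinant does not vanish there.

**Definition 2.2.** A subfield $k$ is *closed* if it contains the coordinates of all regular solutions of systems over $k$.

A closed field is algebraically closed and stable under $E$. Regular solutions are isolated, so every countable set lies in a countable closed field.

### 2.2. Perturbations of the exponential

Fix $R>0$ and put $q(z)=e^{2\pi iz}$. Let $\mathcal F$ be the space of entire functions that are bounded outside $T_R$. It is a Fréchet space with the norms
$$\|g\|_r=\sup_{\mathbb C\setminus T_r}|g|\qquad(r\ge R),$$
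and convergence in $\mathcal F$ implies locally uniform convergence. For $g\in\mathcal F$ set
$$E_g(z)=q(z)\,e^{g(q(z))},\qquad J^NE_g(\bar z)=\big(z_i,E_g^{(l)}(z_i)\big)_{i\le n,\ 0\le l\le N}\in\mathbb C^{n(N+2)}.$$

**Definition 2.3.** A *slice* is an affine subspace of $\mathcal F$ obtained by prescribing the $N$-jet of $g\circ q$ at each point of a finite separated set $A$. We call $N$ its *order* and the points of $A$ its *nodes*. We allow $A=\emptyset$.

A subset of $\mathcal F$ is *thick* if it contains a dense open subset of every slice.

Corollary 3.4 and Proposition 4.2 provide thick sets $\mathcal D_1,\mathcal D_2,\dots$ such that $E_g$ satisfies (AS) and (EC) whenever $g$ lies in all of them.

### 2.3. The construction

Fix $\varepsilon>0$ and an integer $D\ge0$. A *stage* consists of the following data.

- A slice $L$, with nodes $A$ and order $N$, such that the point $J^NE_g(A)$ is algebraic. This point is the same for all $g\in L$.
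- A non-empty open subset $U$ of $L$.
- A finite list of algebraic numbers $u_1,u_2,\dots$, called *marks*, with
$$[\mathbb Q(u_1,\dots,u_t):\mathbb Q(u_1,\dots,u_{t-1})]>t+D. \tag{2.1}$$
Each mark is attached to one node $a$ and equals $a$ or $E_g(a)$. Each node has at least one mark.

A stage is extended by shrinking $L$ and $U$, while keeping the old nodes and appending new marks. The marks will take the place of the Schanuel Property.

Let $\Sigma$ be a system over $\overline{\mathbb Q}$, and let $\mathcal B$ be a closed ball with centre in $\mathbb Q(i)^n$ and rational radius. Let $O(\Sigma,\mathcal B)$ be the set of $g$ for which $\Sigma$ has exactly one solution in $\mathcal B$, that solution being regular and interior. This set is open in $\mathcal F$. Enumerate these pairs as $(\Sigma_\nu,\mathcal B_\nu)$, and fix a complete metric on $\mathcal F$.

We begin with $L=\mathcal F$ and $U=\{\|g\|_R<\log(1+\varepsilon)\}$. In round $\nu$ we take three steps.

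1. Replace $U$ by a non-empty open subset of diameter less than $1/\nu$ whose closure lies in $U\cap\mathcal D_\nu$.
2. If $U$ meets $O(\Sigma_\nu,\mathcal B_\nu)$, extend the stage so that $U\subset O(\Sigma_\nu,\mathcal B_\nu)$ and, for every $g\in U$, all coordinates of the solution in $\mathcal B_\nu$ are congruent to nodes.
3. Extend the stage by a new node that has two marks.

Step (1) is possible because $\mathcal D_\nu$ is thick. Steps (2) and (3) are possible by Corollary 5.2.

*Proof of Theorem 1.1.* By completeness, the sets $U$ have a common point $g$. Put $E=E_g$. The initial choice of $U$ gives (1). The function satisfies (AS) and (EC), which give (2) and (3).

Suppose that $\bar z$ is a regular solution of a system over $\overline{\mathbb Q}$. Then for some $\nu$ we have $g\in O(\Sigma_\nu,\mathcal B_\nu)$, and $\bar z$ is the solution of $\Sigma_\nu$ in $\mathcal B_\nu$. Step (2) was therefore performed in round $\nu$, so $\bar z$ is algebraic. Thus $\overline{\mathbb Q}$ is closed. The systems $z=\alpha$ show, moreover, that every algebraic number is congruent to a node.

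Properties (4) and (5) follow from these facts by Corollary 6.3. ∎

*Proof of Theorem 1.2.* By Corollary 3.3 and Baire's theorem, (SP), (AS) and (EC) hold for a comeagre set of $g$. The remaining assertions are Corollary 6.4. ∎

## 3. Functions in general position

We use Arakelian's theorem [1]. *Let $F\subset\mathbb C$ be closed, and suppose that its complement in the Riemann sphere is connected and locally connected at $\infty$. Then every function continuous on $F$ and holomorphic in its interior is a uniform limit on $F$ of entire functions.*

**Proposition 3.1.** *Let $\bar z\in\mathbb C^n$ be separated. The linear map $\mathcal F\to\mathbb C^{n(N+1)}$ that sends $g$ to the $N$-jets of $g\circ q$ at $z_1,\dots,z_n$ is surjective.*

*Consequently, every point close to $J^NE_g(\bar z)$ has the form $J^NE_{g'}(\bar z')$ with $g'$ close to $g$.*

*Proof.* Take $r\ge R$ larger than every $\operatorname{Re}q(z_i)$. Polynomials in $1/(q-r-1)$ realise arbitrary jets at the distinct points $q(z_i)$. They are bounded on $\mathbb C\setminus T_r$, so by Arakelian's theorem they are uniform limits there of elements of $\mathcal F$. The image of the linear map is therefore dense, and hence is the whole space.

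For fixed $z$, the passage from the $N$-jet of $g\circ q$ to that of $E_g$ is a local biholomorphism. The second statement follows from the inverse function theorem, with $g'-g$ in a suitable finite-dimensional subspace. ∎

The next argument is jet transversality. Le Gal [12] used it in a similar way to obtain transcendence properties of generic smooth functions.

**Proposition 3.2.** *Let $L$ be a slice of codimension $c$, let $Y\subset\mathbb C^{n(N+2)}$ be an algebraic set, and let $\mathcal K$ be a compact set of separated $n$-tuples. Assume one of the following:*

*(a) $\dim Y<n(N+1)$, and no tuple in $\mathcal K$ has a coordinate congruent to a node;*

*(b) $\dim Y<n(N+1)-c$.*

*Then the $g\in L$ with $J^NE_g(\mathcal K)\cap Y=\emptyset$ form a dense open subset of $L$.*

*Proof.* Openness follows from compactness. Put $c'=0$ in case (a) and $c'=c$ in case (b), and let $L_0$ be the vector space parallel to $L$.

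By Proposition 3.1, the $N$-jets of elements of $L_0$ at any tuple of $\mathcal K$ form a space of codimension at most $c'$. By compactness, the same is true for some finite-dimensional $H\subset L_0$ at all tuples in a neighbourhood $\Omega$ of $\mathcal K$. Hence, for any $g\in L$, the holomorphic map
$$\Omega\times H\to\mathbb C^{n(N+2)},\qquad(\bar z,p)\mapsto J^NE_{g+p}(\bar z)$$
has rank at least $n+n(N+1)-c'$ everywhere.

The preimage of $Y$ thus has dimension at most $\dim H+\dim Y-n(N+1)+c'$, which is less than $\dim H$. Its projection to $H$ has measure zero, so arbitrarily small $p$ avoid it. ∎

**Corollary 3.3.** *Let $L$ be a slice and $K\subset\mathbb C$ a countable field. For a comeagre set of $g\in L$, we have $\operatorname{td}(\bar z,E_g(\bar z)/K)\ge n$ for all $n$ and all separated $\bar z\in\mathbb C^n$ with no coordinate congruent to a node.*

*Proof.* Apply case (a), with $N=0$, to all varieties over $K$ of dimension less than $n$ and to countably many compact sets covering these tuples. ∎

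**Corollary 3.4.** *Property (AS) holds on an intersection of countably many thick sets.*

*Proof.* Suppose that (AS) fails. After moving to a general point of the offending arc and reparametrising, we may assume that:

- $\bar z(0)$ is separated, $z_1(t)=z_1(0)+t$, and every $z_i'(0)$ is non-zero;
- the arc $(\bar z,E(\bar z))$ satisfies $n$ polynomial equations whose differentials are independent at $t=0$.

Fix $n$, a bound on the degrees of these equations, and a compact set $\mathcal K$ of separated tuples. It suffices to show that the $g$ admitting no such arc with $\bar z(0)\in\mathcal K$ form a thick set.

Let $m$ be the number of coefficients of the equations. The equations define a manifold of dimension $n$ near the initial point, and $z_1$ is part of a coordinate system on it. The equations, the initial point and the $N$-jet of the arc therefore range over a constructible set of dimension at most $m+n+(n-1)N$.

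Since $z_i'(0)\ne0$, these data determine $J^NE(\bar z(0))$ by rational functions. So this point lies in a fixed algebraic set $Y$ of dimension at most $m+n+(n-1)N$. Given a slice of codimension $c$, take $N>m+c$ and apply case (b). ∎

## 4. Existential closure

We recall the standard predimension formalism [7]. Let $K_0\subset F$ be fields, let $E:F\to F$ be periodic under an additive subgroup $Z\subset K_0$, and let $X\subset F/Z$. For finite $B\subset X$ put
$$K_0\langle B\rangle=K_0(B,E(B)),\qquad\delta(B)=\operatorname{td}(K_0\langle B\rangle/K_0)-|B|.$$
These do not depend on representatives. The function $\delta$ is submodular, and adding one point increases it by at most $1$.

Assume that $\delta\ge0$. Then $d(B)=\min_{B'\supset B}\delta(B')$ is the rank function of a pregeometry $\operatorname{cl}$ on $X$. The set $B$ is *strong* if $d(B)=\delta(B)$. Every finite set lies in a strong set with the same closure. For strong $B$ and $x\in X$ there are two cases.

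- If $x\notin\operatorname{cl}(B)$, then $B\cup\{x\}$ is strong, and $x,E(x)$ are algebraically independent over $K_0\langle B\rangle$.
- If $x\in\operatorname{cl}(B)$, then $x$ lies in a strong $B'\supset B$ with $\delta(B')=\delta(B)$.

We first show that rotund varieties have triangular transcendence bases.

**Proposition 4.1.** *Let $z_1,w_1,\dots,z_n,w_n$ lie in an extension of a field $K$, with $\operatorname{td}(z_J,w_J/K)\ge|J|$ for all $J$. After permuting the indices, there is a set $I$ such that the elements*
$$v_i=z_i\ \ (i\in I),\qquad v_i=w_i\ \ (i\notin I)$$
*are algebraically independent over $K$, and $z_i$ is algebraic over $K(v_1,\dots,v_{i-1})$ for every $i\notin I$.*

*Proof.* By induction, it suffices to choose the first index $i$ and the element $v_1$ so that the other pairs satisfy the hypothesis over $K(v_1)$.

If some $z_i$ is algebraic over $K$, then $w_i$ is not, and we take $v_1=w_i$. For $J\not\ni i$ we have
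$$\operatorname{td}(z_J,w_J/K(w_i))=\operatorname{td}(z_{J\cup\{i\}},w_{J\cup\{i\}}/K)-1\ge|J|.$$

Otherwise, call $J$ *tight* if $\operatorname{td}(z_J,w_J/K)=|J|$. By submodularity, intersections of tight sets are tight. Choose $i$ in a minimal non-empty tight set $J_0$, or arbitrarily if there is none, and take $v_1=z_i$.

Let $J\not\ni i$ be non-empty. If $J$ is not tight, the required inequality is immediate. If $J$ is tight, then $J\cap J_0=\emptyset$ by minimality. The hypothesis for $J\cup J_0$ then gives $\operatorname{td}(z_J,w_J/K(z_{J_0},w_{J_0}))\ge|J|$, which is enough. ∎

**Proposition 4.2.** *Property (EC) holds on an intersection of countably many thick sets.*

*Proof.* Fix $n$, $s$ and a degree bound. Let $b\in\mathbb C^m$ list numbers $c_1,\dots,c_s$ together with the coefficients of polynomials $P_1,\dots,P_n,Q$ in $(\bar z,\bar w)$ of degree within the bound.

Call $b$ *admissible* if $\{P=0,\ Q\neq0\}\subset\mathbb C^n\times(\mathbb C^*)^n$ has a point at which:

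- $\bar z$ is separated and the $dP_i$ are independent;
- on the tangent space, each $dz_i$ is non-zero and each projection to $(z_J,w_J)$ has rank at least $|J|$.

Admissibility is an open condition. The component through such a point is free and rotund of dimension $n$. Conversely, any $V,W$ as in (EC) give an admissible $b$: take the $P_i$ in the ideal of $V$ with generically independent differentials, and take $Q$ vanishing on $W$ and on the other components of $\{P=0\}$, but not on $V$.

A *good solution* for $(b,g)$ is a separated regular solution of $P(\bar z,E_g(\bar z))=0$ at which $Q\ne0$ and no coordinate is congruent to any $c_j$. Let $\mathcal K$ be a compact set of admissible parameters, and let $\mathcal D$ be the set of $g$ that have a good solution for every $b\in\mathcal K$. The set $\mathcal D$ is open, by the implicit function theorem and compactness. Countably many such sets ensure (EC), so it remains to show that $\mathcal D$ is dense in every slice.

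Let $L$ be a slice with nodes $A_0$, let $g_0\in L$, and let $r\ge R$ exceed $\operatorname{Re}q(a)$ for all $a\in A_0$. We approximate $g_0$ in the norm $\|\cdot\|_r$.

*Step 1: a function in general position.* Put $M=3m+1$ and $K_0=\mathbb Q(A_0)$. Choose a set $A$ of $m+nM$ purely imaginary numbers, algebraically independent over $K_0$, with $q(a)>r$ for all $a\in A$.

By Proposition 3.1, a small change of $g_0$ within $L$ makes $A\cup E_{g_0}(A)$ algebraically independent over $K_0$. Now prescribe the jets at $A$ as well, and apply Corollary 3.3 over $K_0(A,E_{g_0}(A))$. This gives $h\in L$, arbitrarily close to $g_0$, such that for $E=E_h$ and $X=(\mathbb C/\mathbb Z)\setminus A_0$ we have
$$\delta(B)\ge|B\cap A|\qquad\text{for all finite }B\subset X.$$
In particular $\delta\ge0$, and $A$ is independent in the pregeometry.

*Step 2: solutions with vertical lines.* A *comb solution* for $b$ is a point of $\{P=0,\ Q\ne0\}$ with the following properties.

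- The tuple $\bar z$ is separated and has no coordinate congruent to any $c_j$.
- Each index $i$ is either *vertical*, meaning that $z_i\in A$, or *ordinary*, meaning that $w_i=E(z_i)$ and $z_i$ is congruent to no element of $A$.
- The point is a regular solution of $P=0$ in the unknowns $w_i$ for vertical $i$ and $z_i$ for ordinary $i$.

We claim that every admissible $b$ has $2m+1$ comb solutions whose ordinary coordinates $z_i$, taken all together, are pairwise incongruent.

Choose a strong $B$ with $d(B)\le m$ such that $K_0\langle B\rangle$ contains the coordinates of $b$, and let $K$ be the algebraic closure of this field. Choose $A^*\subset A$ of size $nM$ and independent over $B$. Then $B\cup A^*$ is strong, and $A^*\cup E(A^*)$ is algebraically independent over $K$.

Let $V$ be the component given by admissibility, which is defined over $K$. The power $V^M$ is again free and rotund. Apply Proposition 4.1 to its coordinate functions, and let $F_i$ be the algebraic closure of $K(v_1,\dots,v_i)$. We construct compatible $K$-embeddings $\sigma:F_i\to\mathbb C$ such that:

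- the $z_j$ with $j\in I$, $j\le i$, are sent to distinct elements of $A^*$;
- $\sigma(w_j)=E(\sigma(z_j))$ for $j\notin I$, $j\le i$;
- these values $\sigma(w_j)$ are algebraically independent over $K(A^*,E(A^*))$.

The unused elements of $A^*$ are then transcendental over $\sigma(F_i)$. So if the next index is in $I$, we send its coordinate $z_i$ to one of them.

If the next index $i$ is not in $I$, then $\sigma(z_i)$ is already defined. By freeness it lies outside $K$ and is incongruent to the earlier $\sigma(z_j)$. It is also incongruent to the unused elements of $A^*$. Thus $C=\{\sigma(z_j):j\le i,\ j\notin I\}$ represents distinct points of $X\setminus(B\cup A^*)$. Since $B\cup A^*$ is strong,
$$\operatorname{td}\big(C,E(C)/K(A^*,E(A^*))\big)\ge|C|.$$
As $C$ is algebraic over $K(A^*,E(C))$, the values $E(C)$ are algebraically independent over $K(A^*,E(A^*))$. We may therefore set $\sigma(w_i)=E(\sigma(z_i))$.

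At the end we have a generic point of $V^M$ over $K$. Consider a tangent vector there with $dz_i=0$ for $i\in I$ and $dw_i=E'(z_i)\,dz_i$ for $i\notin I$. For $i\notin I$, the form $dz_i$ is a combination of the earlier $dv_j$. Hence all the $dv_i$ vanish, by induction, and the vector is zero. This proves regularity in each of the $M$ factors.

All $nM$ coordinates $\sigma(z_i)$ are pairwise incongruent. So at most $m$ factors have a coordinate congruent to an element of $A\setminus A^*$, and the remaining factors prove the claim.

*Step 3: a path to infinity.* Comb solutions persist, and vary holomorphically, when $b$ moves slightly. We can thus cover $\mathcal K$ by finitely many open balls, each carrying $2m+1$ bounded holomorphic families of comb solutions as in Step 2. Let $\rho$ exceed all the $q(a)$ with $a\in A$, and all the $|q(z_i)|$ for ordinary coordinates in these families.

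For a real polynomial $\Pi$ of degree at most $2m$, put
$$\phi(x)=\Pi(x)\prod_{a\in A}(x-q(a))\quad(r\le x\le\rho),\qquad\phi(x)=\phi(\rho)\quad(x\ge\rho).$$
The curve $\gamma=\{x+i\phi(x):x\ge r\}$ passes through $q(A)$.

Any $2m+1$ distinct points of $\gamma\setminus q(A)$ with real part at most $\rho$ determine $\Pi$ by Lagrange interpolation. Suppose that, for some $b$ in one of the balls, each of the $2m+1$ solutions has an ordinary coordinate with $q(z_i)\in\gamma$. Then $\Pi$ lies in the image of one of finitely many real analytic maps from open subsets of $\mathbb R^{2m}$ to $\mathbb R^{2m+1}$. These images have measure zero. We choose $\Pi$ outside them, and so small that $|\phi|<1/2$.

Every $b\in\mathcal K$ now has a comb solution whose ordinary points $q(z_i)$ avoid $\gamma$. By compactness, we can require their distance from $\gamma$ to exceed a fixed $\tau\in(0,1/2)$.

*Step 4: approximation.* Let
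$$G=\{x+iy:x>r,\ |y-\phi(x)|<\tau\}\subset T_r,$$
and choose disjoint closed discs $\Delta_a\subset G$ centred at the points $q(a)$, $a\in A$. Arakelian's theorem applies to $(\mathbb C\setminus G)\cup\bigcup_a\Delta_a$. For each integer $\lambda\ge1$ it gives $p_\lambda\in\mathcal F$ with
$$|p_\lambda|<1/\lambda\ \text{ outside }G,\qquad|h(q)+p_\lambda(q)-\lambda(q-q(a))|<1/\lambda\ \text{ on }\Delta_a.$$

The jets of $p_\lambda\circ q$ at $A_0$ tend to zero. By Proposition 3.1 we can cancel them, up to the order of $L$, with functions $\tilde p_\lambda$ tending to zero in $\mathcal F$. Then $g_\lambda=h+p_\lambda-\tilde p_\lambda$ lies in $L$, and $\|g_\lambda-h\|_r\to0$.

Near the ordinary coordinates, $E_{g_\lambda}$ converges uniformly to $E$. For $a\in A$ we have
$$E_{g_\lambda}(a+\zeta/\lambda)\longrightarrow q(a)\,e^{q'(a)\zeta}$$
locally uniformly in $\zeta\in\mathbb C$, and the limit is a covering map onto $\mathbb C^*$.

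Substitute $z_i=a+\zeta_i/\lambda$ for each vertical coordinate equal to $a$. The system $P(\bar z,E_{g_\lambda}(\bar z))=0$ then converges, locally uniformly in the unknowns and in $b$, to a system of which the comb solution gives a regular zero. So each $b\in\mathcal K$ has a neighbourhood on which good solutions exist for all large $\lambda$. By compactness, $g_\lambda\in\mathcal D$ for large $\lambda$. ∎

## 5. Points with algebraic coordinates

We now justify steps (2) and (3) of the construction. Fix a stage with data $L,A,N,U$.

**Proposition 5.1.** *Let $g\in U$ and $N'\ge N$, and let $\bar b$ be such that $A\cup\bar b$ is separated. Let $v_1,\dots,v_k$ be algebraically independent coordinates of $(\bar b,E_g(\bar b))$, and put $\xi=J^{N'}E_g(A,\bar b)$.*

*There are $g'\in U$ and $\bar b'$, arbitrarily close to $g$ and $\bar b$, such that the point $\xi'=J^{N'}E_{g'}(A,\bar b')$ is algebraic and satisfies every polynomial relation over $\overline{\mathbb Q}$ satisfied by $\xi$. Moreover, the corresponding coordinates $v'_1,\dots,v'_k$ can be appended to the marks without violating (2.1).*

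*Proof.* Let $Y$ be the locus of $\xi$ over $\overline{\mathbb Q}$. Extend $v_1,\dots,v_k$ to a transcendence basis consisting of coordinates of $\xi$. Since $\xi$ is generic, these coordinates form an analytic chart of $Y$ near $\xi$, and points with algebraic chart coordinates are algebraic.

The algebraic numbers of degree greater than a given bound over a given number field are dense in $\mathbb C$. Choosing the chart coordinates one at a time, we get $\xi'\in Y(\overline{\mathbb Q})$, arbitrarily close to $\xi$, for which (2.1) holds.

Proposition 3.1 realises $\xi'$ by some $g'$ close to $g$. The algebraic coordinates of $\xi$ are constant on $Y$, so the nodes and the point $J^NE_g(A)$ have not changed. The $N$-jets of $g\circ q$ and $g'\circ q$ at a node can then differ only by a constant in $2\pi i\mathbb Z$. For $g'$ close to $g$ this constant is zero, and $g'\in U$. ∎

**Corollary 5.2.** *Steps (2) and (3) can always be performed.*

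*Proof.* For step (2), choose $g\in U\cap O(\Sigma,\mathcal B)$ satisfying Corollary 3.3 with $K=\overline{\mathbb Q}$. Let $\bar b$ represent those congruence classes of coordinates of the solution that contain no node. Proposition 4.1 gives algebraically independent elements $v_i\in\{b_i,E_g(b_i)\}$. Apply Proposition 5.1, with $N'$ also at least the order of the derivatives in $\Sigma$.

The solution consists of integer translates of points of $A\cup\bar b$, so its equations are polynomial relations on $\xi$. The same translates of the points of $A\cup\bar b'$ therefore solve $\Sigma$ for every function with jets $\xi'$. They lie in $\mathcal B$ if $\bar b'$ is close to $\bar b$. We take the slice $L'$ through $g'$ with nodes $A\cup\bar b'$ and order $N'$, the open set $U\cap O(\Sigma,\mathcal B)\cap L'$, and the new marks $v_i'$.

For step (3), choose a transcendental $b$. By Proposition 3.1 there is $g\in U$ such that $b$ and $E_g(b)$ are algebraically independent. Apply Proposition 5.1 to these two coordinates. ∎

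## 6. Definable sets

The first statement is the analogue of a theorem of Kirby [8] on exponential fields. The use of derivations in its proof follows Wilkie [15].

**Proposition 6.1.** *Suppose that $E$ satisfies (AS) and that $k$ is closed. If $\bar z\in(\mathbb C\setminus k)^n$ is separated and $n\ge1$, then $\operatorname{td}(\bar z,E(\bar z)/k)\ge n+1$.*

*Proof.* Consider the ring of functions on $\mathbb C^n$ generated over $k$ by the coordinates $x_j$ and the $E^{(l)}(x_j)$. Let $\mathfrak p$ be the ideal of those that vanish at $\bar z$. Choose $F_1,\dots,F_r\in\mathfrak p$ with independent differentials at $\bar z$ and with $r$ maximal. We may assume that their Jacobian with respect to $x_1,\dots,x_r$ is non-zero. Near $\bar z$ they define a connected manifold $\mathcal M$.

The derivations
$$F\mapsto\det\frac{\partial(F_1,\dots,F_r,F)}{\partial(x_1,\dots,x_r,x_l)}\qquad(l>r)$$
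span the tangent bundle of $\mathcal M$ near $\bar z$. They preserve $\mathfrak p$, by the maximality of $r$. So every element of $\mathfrak p$ vanishes to infinite order on $\mathcal M$ at $\bar z$, and hence vanishes on $\mathcal M$.

The points of $\mathcal M$ whose last $n-r$ coordinates lie in $k$ are regular solutions of systems over $k$. They therefore lie in $k^n$, and they are dense in $\mathcal M$. Since $z_i\notin k$, no coordinate is constant on $\mathcal M$.

Choose a holomorphic arc in $\mathcal M$ through $\bar z$ on which every coordinate is non-constant. It satisfies all the polynomial relations of $(\bar z,E(\bar z))$ over $k$, so (AS) gives the result. ∎

To control first-order formulas we pass to ultraproducts. Fix a non-principal ultrafilter $\mathcal U$ on $\mathbb N$, and write ${}^*\mathbb Z$, ${}^*\mathbb Q$, and so on for ultrapowers. Let
$$\mathbf M=\prod_{\mathcal U}\mathbb C_{E_\nu},\qquad\mathbf M'=\prod_{\mathcal U}\mathbb C_{E'_\nu},$$
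where all the functions satisfy (AS) and (EC). Here the prime does not denote a derivative. Both structures are $\aleph_1$-saturated and have period group ${}^*\mathbb Z$. They satisfy (EC) with ${}^*\mathbb Z$ in place of $\mathbb Z$, because irreducibility and dimension are definable in families.

Let $S$ be either $\emptyset$ or $\overline{\mathbb Q}$. In the second case, assume that $\mathbf M=\mathbf M'$ and $E(S)\subset S$. We use the predimension with
$$K_0={}^*\mathbb Q(S),\qquad X=({}^*\mathbb C/{}^*\mathbb Z)\setminus S.$$

Let $\mathbf k$ be an ultraproduct of closed fields $k_\nu$. By Proposition 6.1 and Łoś's theorem,
$$\delta(B)\ge\delta(B\cap\mathbf k)+1\qquad\text{for every finite }B\subset X\text{ with }B\not\subset\mathbf k. \tag{6.1}$$
If $\delta\ge0$, it follows that the closure of a finite subset of $\mathbf k$ stays in $\mathbf k$. Every finite set lies in such a $\mathbf k$ with all the $k_\nu$ countable, so the pregeometry has infinite dimension.

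**Proposition 6.2.** *Suppose that $\delta\ge0$ in both $\mathbf M$ and $\mathbf M'$. Then $\mathbf M\equiv\mathbf M'$. Moreover, if $B$ is strong in $\mathbf M$, then all elements whose classes lie in $X\setminus\operatorname{cl}(B)$ have the same type over $K_0\langle B\rangle$.*

*Proof.* Consider the $K_0$-isomorphisms $\sigma:K_0\langle B\rangle\to K_0\langle B'\rangle$, with $B$ strong in $\mathbf M$ and $B'$ strong in $\mathbf M'$, that send $B$ onto $B'$ and commute with the functions on $B$. The identity of $K_0$ is one of them.

Let $x$ be algebraic over $K_0\langle B\rangle$, with its class in $X\setminus B$. Then $E(x)$ is transcendental over that field, because $B$ is strong. The same holds for $B'$. So these maps preserve the graph of the function in both directions, and they are partial isomorphisms.

We check the forth property; the back property is symmetric. Elements congruent to $S$ are already in $K_0$. An element outside $\operatorname{cl}(B)$ can be sent to any element outside $\operatorname{cl}(B')$, and such elements exist.

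An element of $\operatorname{cl}(B)$ is reached by finitely many minimal extensions $B\subsetneq B\cup C$ with $\delta(B\cup C)=\delta(B)$. So it suffices to treat one such extension. Extend $\sigma$ to the algebraic closure $K$ of $K_0\langle B\rangle$.

If some $x\in C$ lies in $K$, then $C=\{x\}$ by minimality. Both $E(x)$ and $E'(\sigma(x))$ are transcendental over the respective fields, and we send the first to the second.

Otherwise the locus $V$ of $(C,E(C))$ over $K$ is free and rotund of dimension $|C|$, and so is $\sigma(V)$. By (EC) and saturation, $\sigma(V)$ contains a point $(C',E'(C'))$ with $C'$ separated and incongruent to the countable set $S\cup B'$. Since $B'$ is strong, this point is generic over $\sigma(K)$, and $B'\cup C'$ is strong. We send $C$ to $C'$.

The maps thus form a back-and-forth system, so they are elementary. The last assertion follows by taking $\mathbf M'=\mathbf M$ and extending the identity of $K_0\langle B\rangle$. ∎

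Suppose in particular that $\mathbf M$ is the ultrapower of a single $\mathbb C_E$ and that $\delta\ge0$. Then $\mathbb C_E$ is quasiminimal. Indeed, finitely many parameters lie in a countable closed field $k$. The elements of $\mathbb C\setminus k$ lie outside ${}^*k$, hence outside the closure of the parameters, so they all have the same type over them.

**Corollary 6.3.** *The function constructed in Section 2.3 satisfies properties (4) and (5) of Theorem 1.1.*

*Proof.* Let $\mathbf M$ be the ultrapower of $\mathbb C_E$, and take $S=\overline{\mathbb Q}$. Let $B\subset X$ be finite and contained in ${}^*\overline{\mathbb Q}$.

Each class in $B$ is represented by a sequence of nodes. It therefore has an associated sequence of marks $(u_{t(\nu)})_\nu$, which gives an element of $K_0\langle B\rangle$. Different classes have different indices for almost all $\nu$. Since the classes are not in $S$, the indices tend to infinity along $\mathcal U$.

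Order these sequences by their indices. If one were algebraic over the field generated by ${}^*\mathbb Q$ and the earlier ones, Łoś's theorem would bound its degree for almost all $\nu$, contrary to (2.1). They are therefore algebraically independent over ${}^*\mathbb Q$, and over its algebraic extension $K_0$. This proves that $\delta(B)\ge0$.

Let $a^*$ be given by a sequence of distinct nodes with two marks. The same argument shows that $\delta(B)\ge1$ whenever $a^*\in B$.

Since $\overline{\mathbb Q}$ is closed, (6.1) now gives $\delta(B)\ge1$ for every finite $B\not\subset{}^*\overline{\mathbb Q}$. Hence $\delta\ge0$ everywhere, which proves (4). It also follows that $a^*$ and all transcendental complex numbers lie outside $\operatorname{cl}(\emptyset)$. By Proposition 6.2 they have the same type over $\overline{\mathbb Q}$.

A formula with algebraic parameters that holds of a transcendental number thus holds of $a^*$. By Łoś's theorem, it holds of some algebraic number. The Tarski–Vaught test gives (5). ∎

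**Corollary 6.4.** *If $E_g$ satisfies (SP), (AS) and (EC), then it satisfies (SEC) and (CCP), and $\mathbb C_{E_g}$ is quasiminimal. All such structures have the same theory, and each sentence of it holds in some $\overline{\mathbb Q}_E$ as in Theorem 1.1.*

*Proof.* Let $V$ be free and rotund of dimension $n$, defined over a finitely generated field $K$. Work in $\mathbb C/\mathbb Z$ over $\mathbb Q$, and choose a strong set $B$ containing generators of $K$. By (EC), $V$ has a point $(\bar z,E_g(\bar z))$ with $\bar z$ separated and incongruent to $B$. Since $B$ is strong, this point is generic. This proves (SEC).

Let $k\supset K$ be countable and closed. For any generic point $(\bar z,E_g(\bar z))$ of $V$, put $J=\{i:z_i\in k\}$. The remaining coordinates have transcendence degree at most $n-\dim V_J\le n-|J|$ over $k$. Proposition 6.1 forces $|J|=n$, which proves (CCP).

Now take $S=\emptyset$. By (SP), $\delta\ge0$ in the ultrapower of $\mathbb C_{E_g}$. Proposition 6.2 gives quasiminimality and the common theory.

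Finally, let $E'_\nu$ be the function of Section 2.3 constructed with $D=\nu$. The lower bound in (2.1) now tends to infinity with $\nu$ for every sequence of marks. So the proof of Corollary 6.3 gives $\delta\ge0$ in $\mathbf M'$ with $S=\emptyset$. Hence $\mathbf M'\equiv\mathbb C_{E_g}$. Each sentence true in $\mathbb C_{E_g}$ therefore holds in some $\mathbb C_{E'_\nu}$, and in its elementary substructure $\overline{\mathbb Q}_{E'_\nu}$. ∎

**Remark 6.5.** Step 4 of Proposition 4.2 makes the function arbitrarily steep at finitely many points while barely changing it at the other coordinates of the solutions. The equation $\exp'=\exp$ leaves no such freedom, and this is why the method does not reach the exponential itself.
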